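\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm,enumerate,array}
\usepackage{hyperref}

\numberwithin{equation}{section}
\swapnumbers

\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Cons}[equation]{Construction}
\theoremstyle{remark}
\newtheorem{Rem}[equation]{Remark}
\newtheorem{Not}[equation]{Notation}

\newcommand{\nc}{\newcommand}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Fam}{Fam}
\DeclareMathOperator{\Ob}{Ob}
\nc{\sHom}{\underline{\mathrm{Hom}}}
\nc{\rmH}{\mathrm{H}}
\nc{\kk}{\Bbbk}
\nc{\bbC}{\mathbb{C}}
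\nc{\bbF}{\mathbb{F}}
\nc{\bbZ}{\mathbb{Z}}
\nc{\cA}{\mathcal{A}}
\nc{\hA}{\widehat{\mathcal{A}}}
\nc{\cI}{\mathcal{I}}
\nc{\QG}{\mathcal{S}_p(G)}
\nc{\rT}{\mathrm{T}}
\nc{\inv}{^{-1}}
\nc{\eps}{\epsilon}
\nc{\cj}[2]{{}^{#1}\!#2}
\nc{\SL}{\mathrm{SL}}
\nc{\GL}{\mathrm{GL}}
\nc{\PSL}{\mathrm{PSL}}
\nc{\PGL}{\mathrm{PGL}}
\nc{\SO}{\mathrm{SO}}
\nc{\Alt}{\mathfrak{A}}
\nc{\Sym}{\mathfrak{S}}

\begin{document}

\title[Endotrivial representations and an inflated Quillen complex]{Endotrivial representations of finite groups and line bundles on an inflated Quillen complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the whole group of endotrivial representations of a finite group, over any field of characteristic~$p$, by equivariant line bundles on the Quillen complex with some edges replaced by $2$-spheres. We deduce the optimal bound on the cokernel of restriction to the stable elements of a Sylow subgroup, and we compute this cokernel for all finite simple groups.
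\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\kk$ is a field of characteristic~$p>0$ and $G$ is a finite group with a non-trivial Sylow $p$-subgroup~$P$. We write $\rT(G)=\rT_\kk(G)$ for the group of \emph{endotrivial} $\kk G$-modules, that is, of invertible objects in the stable module category.

For $\kk$ algebraically closed, Balmer~\cite{Bal18} identified the kernel $\rT(G,P)$ of the restriction $\rT(G)\to\rT(P)$ with the prime-to-$p$ torsion of $\Pic^G(\QG)$, the group of equivariant complex line bundles on the Brown complex. The Brown complex cannot account for the rest of~$\rT(G)$, because $\Pic^G(\QG)$ is finite (Remark~\ref{rem:Balmer}). We show that a small modification of it does.

Let $\cA$ be the Quillen complex of non-trivial elementary abelian $p$-subgroups, which is $G$-homotopy equivalent to~$\QG$. Fix an elementary abelian subgroup $E_0\le P$ of largest possible rank. Let $\cI$ be the set of maximal elementary abelian $p$-subgroups of~$G$ which have rank two and are not conjugate to~$E_0$, and let $s$ be the number of conjugacy classes in~$\cI$. Consider the edges $C<F$ of~$\cA$ with $F\in\cI$ and with $C$ central in some Sylow subgroup. We \emph{inflate} each of them into a $2$-sphere with poles $C$ and~$F$, which the stabilizer of the edge rotates according to its action on~$C$. This gives a $G$-space~$\hA$ (Construction~\ref{cons:hat}). Let $\Pic^G_\kk(\hA)\subseteq\Pic^G(\hA)$ consist of the line bundles on whose fibers the vertex stabilizers act by roots of unity of orders that occur in~$\kk^*$.

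Call a $p$-group \emph{exceptional} if it is cyclic, generalized quaternion or semidihedral. Put $P_0=P$ if $P$ is exceptional and $P_0=E_0$ otherwise. Our main result is proved in Section~\ref{sec:results}.

\begin{Thm}\label{thm:main}
For every $G$, $p$ and~$\kk$ there is an exact sequence
\[
0\longrightarrow \Pic^G_\kk(\hA)\longrightarrow \rT_\kk(G)\xrightarrow{\ \Res\ }\rT_\kk(P_0)\longrightarrow 0 .
\]
It splits, except possibly when $p$ is odd and $P$ is cyclic. If $\kk$ is algebraically closed and $P$ is not exceptional, then
\[
\rT_\kk(G)\ \simeq\ \bbZ\ \oplus\ \Pic^G(\hA)\big/(p\text{-power torsion}).
\]
\end{Thm}

The summand $\bbZ$ is generated by the syzygy of the trivial module. The degrees of a line bundle on the spheres record the restrictions of the module to the subgroups in~$\cI$, and Balmer's isomorphism is the case of degree zero. For cyclic~$P$ the extension is given in Remark~\ref{rem:cyclic}.

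The theorem therefore says which endotrivial $\kk P$-modules extend to~$G$. An obvious necessary condition is to lie in the subgroup $\rT(P)^G$ of $G$-stable elements (Definition~\ref{def:stable}). We set
\[
\Ob_\kk(G):=\Coker\big(\rT_\kk(G)\to\rT_\kk(P)^G\big).
\]
Theorem~\ref{thm:formula} gives a formula for this group in terms of normalizers. It has the following optimal bound.

\begin{Thm}\label{thm:bound}
If $p=2$ then $\Ob_\kk(G)=0$. If $p$ is odd then $\Ob_\kk(G)$ is a quotient of $(\bbZ/(p-1))^s$, and $s\le p$. For every odd~$p$ and every~$\kk$, there is a simple group~$G$ with $\Ob_\kk(G)\simeq(\bbZ/(p-1))^p$.
\end{Thm}

For simple groups we obtain the complete answer. As usual $\eps=\pm1$, and $\PSL^\eps$ means $\PSL$ if $\eps=1$ and $\mathrm{PSU}$ if $\eps=-1$.

\begin{Thm}\label{thm:simple}
Let $G$ be a finite simple group and let $\kk$ be algebraically closed. Then $\Ob_\kk(G)=0$ except in the following cases, in all of which $p$ is odd.
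\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|l|l}
G&\text{conditions}&\Ob_\kk(G)\\ \hline
\Alt_n& p^2\le n<p^2+p&\bbZ/(p-1)\\
\PSL_p^\eps(q)& p\mid q-\eps,\text{ and }9\mid q-\eps\text{ if }p=3&(\bbZ/(p-1))^p\\
\PSL_3(p)& p\equiv1 \bmod 3&\bbZ/3\\
{}^3D_4(q)& p=3,\ 3\nmid q&\bbZ/2\\
M_{24},\ He& p=3&\bbZ/2\\
Co_1& p=5&\bbZ/4\\
He,\ O'N& p=7&\bbZ/3\\
Fi_{24}'& p=7&(\bbZ/3)^2\\
\text{Monster}& p=7&\bbZ/6\\
\text{Monster}& p=13&\bbZ/3
\end{array}
\]
\end{Thm}

Here is how these statements relate to earlier work. The groups $\rT(P)$ are known by the theorems of Dade~\cite{Dad78}, Alperin~\cite{Alp01} and Carlson--Th\'evenaz~\cite{CT00,CT04,CT05}, which we use. The rank of $\rT(G)$ was found in~\cite{CMN06}, and groups with exceptional Sylow subgroup were treated in~\cite{MT07,CMT13}. Grodal~\cite{Gro23} identified $\rT(G,P)$, over any field, with the first cohomology of the orbit category and with a group of compatible characters of normalizers. We borrow two ideas from him: to let normalizers act on one-dimensional Tate cohomology groups, and to reduce to these characters by Symonds' theorem~\cite{Sym98}.

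Generators for the torsion-free part of $\rT(G)$ were studied in~\cite{CMT14}. Balmer~\cite{Bal15} expressed the image of $\rT(G)\to\rT(P)$ as the kernel of an obstruction map to a \v Cech cohomology group, and his gluing theorem is our tool for building modules. The closest work to ours is that of Barthel, Grodal and Hunt~\cite{BGH}, announced in~\cite[\S1]{Gro23}, which describes this image by higher algebra. We have not been able to consult it. As we recall its announcements, it expresses the obstruction through types and the action of normalizers on subgroups of order~$p$, shows that it vanishes for $p=2$ and is killed by $p-1$, and finds it non-zero for certain groups~$\PSL_3(p)$. We claim no priority for those facts, and Theorem~\ref{thm:formula} may overlap with their description.

To our knowledge, the realization of the whole of $\rT(G)$ by line bundles, the optimality in Theorem~\ref{thm:bound} and the classification in Theorem~\ref{thm:simple} are new. For simple groups, the papers \cite{CHM10,CGMN22,LM15} give the rank of the image of restriction, whereas Theorem~\ref{thm:simple} gives its cokernel. Only Theorem~\ref{thm:simple} depends on the classification of finite simple groups.

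\section{The Quillen complex and types of representations}\label{sec:setup}

We first record the facts on subgroups and on $\rT(P)$ that are used later.

\begin{Not}
Groups act on the left, with $\cj gE=gEg\inv$ and $E^g=g\inv Eg$. We write $\cA=\cA_p(G)$ both for the poset of non-trivial elementary abelian $p$-subgroups and for its order complex, and $N_G(E,F)=N_G(E)\cap N_G(F)$. A \emph{line} is a subgroup of order~$p$. It is \emph{central} if it lies in the center of some Sylow $p$-subgroup of~$G$. For a line~$C$, the character
\[
\omega_C:N_G(C)\to\bbF_p^*\subseteq\kk^*
\]
is defined by $gxg\inv=x^{\omega_C(g)}$ for $x\in C$. An edge $C<F$ of~$\cA$ is \emph{special} if $F\in\cI$ and $C$ is central. All other edges are \emph{ordinary}. A special edge is not a face of any $2$-simplex.
\end{Not}

\begin{Rem}\label{rem:top}
The inclusion $\cA\subseteq\QG$ is a $G$-homotopy equivalence~\cite{Qui78,TW91}. Hence $\cA_p(Q)$ is contractible for every $p$-group $Q\neq1$, and $\cA/G$ is contractible by Symonds' theorem~\cite{Sym98}. The stabilizer of a simplex fixes it pointwise, so the $G$-invariant cochains of~$\cA$ are the cellular cochains of~$\cA/G$.
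\end{Rem}

\begin{Lem}\label{lem:local}
Suppose that $\cI\neq\varnothing$. Then $Z(P)$ is cyclic, so the central lines are the conjugates of $Z:=\Omega_1(Z(P))$. Let $F$ be a maximal element of~$\cA$ of rank two.
\begin{enumerate}[\rm(a)]
\item Let $C<F$ be a non-central line and $S\ge F$ a Sylow $p$-subgroup of~$C_G(C)$. Then $F=\Omega_1(S)\le Z(S)$. Every element of~$\cA$ properly containing~$C$ is $C_G(C)$-conjugate to~$F$.
\item Either $F$ contains exactly one central line and $N_G(F)$ is transitive on the other $p$ lines, or all lines of~$F$ are central and $N_G(F)/C_G(F)$ contains~$\SL(F)$.
\end{enumerate}
\end{Lem}

In the second case of~(b) we call $F$ \emph{homogeneous}. In both cases, the edges joining a conjugate of~$F$ to a central line form one $G$-orbit.

\begin{proof}
A maximal element of~$\cA$ contains every element of order~$p$ that centralizes it. If $Z(P)$ were not cyclic, a member of~$\cI$ lying in~$P$ would equal $\Omega_1(Z(P))$. It would then contain all elements of order~$p$ of~$P$, and so equal~$E_0$, which is excluded.

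(a) Choose a Sylow subgroup $P'\ge S$ of~$G$. Its central line $Z'$ lies in~$F$ and differs from~$C$. So $F=CZ'$ is central in~$S$, and $F=\Omega_1(S)$ by maximality. The last claim follows from Sylow's theorem in~$C_G(C)$.

(b) The central line of any Sylow subgroup containing~$F$ lies in~$F$. Let $Z'<F$ be any central line and choose a Sylow subgroup $P'$ of~$G$ with $F\le P'\le C_G(Z')$. Since $Z(P')$ is cyclic, $S=C_{P'}(F)$ is a proper subgroup of~$P'$, and $F=\Omega_1(S)$. An element of $N_{P'}(S)\smallsetminus S$ therefore induces on~$F$ a transvection with axis~$Z'$, which permutes the other $p$ lines cyclically. Two transvections with different axes generate $\SL(F)$.
\end{proof}

\begin{Not}\label{not:type}
We write $\Omega^j$ for the $j$-th syzygy of the trivial $\kk G$-module and for its restrictions, $\simeq$ for stable isomorphism, and $\sHom_Q$ for stable morphisms of $\kk Q$-modules. Let $Q\ne1$ be a $p$-group and let $U\simeq V$ be endotrivial $\kk Q$-modules. Then $\sHom_Q(U,V)\cong\hat\rmH^0(Q,\kk)=\kk$. So we have the following fact, which we use constantly:
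\begin{equation}\label{eq:rigid}
\parbox{0.8\textwidth}{\emph{$\sHom_Q(U,V)$ is one-dimensional, its non-zero elements are isomorphisms, and restriction to any non-trivial subgroup of~$Q$ is bijective on it.}}
\end{equation}
By Dade~\cite{Dad78}, if $E$ is elementary abelian then $\rT(E)$ is generated by~$\Omega^1$. It is infinite if $E$ has rank at least two. For a line, it has order $2$ if $p$ is odd and is trivial if $p=2$. The \emph{type} of an endotrivial module~$W$ is the integer-valued function $n_W$, on elementary abelian subgroups of rank at least two, defined by $W|_E\simeq\Omega^{n_W(E)}$.
\end{Not}

\begin{Thm}[Alperin, Carlson--Th\'evenaz \cite{Alp01,CT00,CT04,CT05}]\label{thm:CT}
Let $Q\ne 1$ be a $p$-group.
\begin{enumerate}[\rm(a)]
\item Suppose that $Q$ is not exceptional. Then $W\mapsto n_W$ embeds $\rT(Q)$, with finite index, in the group of conjugation-invariant integer-valued functions $n$ on the elementary abelian subgroups of~$Q$ of rank at least two such that $n(E)=n(F)$ whenever $E\le F$. If $p$ is odd, the image consists of those $n$ which are constant modulo~$2p$.
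\item If $Q$ is cyclic then $\rT(Q)$ is generated by~$\Omega^1$ and has order at most~$2$. The group $\rT(Q_8)$ is $\bbZ/4$ or $\bbZ/4\oplus\bbZ/2$, depending on~$\kk$.
\end{enumerate}
\end{Thm}

Part~(a) holds over every field, because extension of scalars is injective on $\rT(Q)$ and the generators in~\cite{CT04} are built from relative syzygies, which are defined over~$\bbF_p$.

\begin{Def}\label{def:stable}
For $g\in G$, let $\cj gW$ denote the $\kk P$-module $W$ with $x\in P\cap P^g$ acting as~$gxg\inv$. A class $W\in\rT(P)$ is \emph{$G$-stable} if $W\simeq\cj gW$ over $P\cap P^g$ for all~$g$. These classes form the subgroup~$\rT(P)^G$. We denote by $\rT_0(G)\subseteq\rT(G)$ and $\rT_0(P)^G\subseteq\rT(P)^G$ the kernels of restriction to~$E_0$.
\end{Def}

\begin{Prop}\label{prop:stable}
A class $W\in\rT(P)$ is $G$-stable if and only if $n_W$ takes equal values on $G$-conjugate subgroups. In that case $n_W$ extends to a $G$-invariant function on the elements of~$\cA$ of rank at least two, and for $W\in\rT_0(P)^G$ this function vanishes outside~$\cI$. If $P$ is not exceptional, $W\mapsto n_W$ identifies $\rT_0(P)^G$ with a subgroup $\Lambda$ of finite index in~$\bbZ^{\cI/G}$, and $\Lambda=2p\,\bbZ^{\cI/G}$ for odd~$p$.
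\end{Prop}

\begin{proof}
The condition on $n_W$ is clearly necessary. Assume that it holds. By Alperin's fusion theorem~\cite{Alp67}, it suffices to show that $W|_Q\in\rT(Q)$ is fixed by $N_G(Q)$ whenever $1\neq Q\le P$ and $N_P(Q)$ is a Sylow subgroup of~$N_G(Q)$. It is fixed by $N_P(Q)$, so we need only consider elements of order prime to~$p$. If $Q$ is not exceptional, use Theorem~\ref{thm:CT}(a). If $Q$ is cyclic or $Q=Q_8$, these elements act trivially on $\rT(Q)$ by Theorem~\ref{thm:CT}(b), since the automorphism groups of $\bbZ/4$ and $\bbZ/4\oplus\bbZ/2$ are $2$-groups. The other exceptional groups have no non-trivial automorphism of odd order.

Now let $W\in\rT_0(P)^G$ and let $F\notin\cI$ have rank at least two. To see that $n_W(F)=0$, we may assume that $F$ is maximal in~$\cA$ and lies in~$P$. If $F$ has rank two, it is conjugate to~$E_0$. Otherwise $F$ and $E_0$ have rank at least three, and $P$ has a normal elementary abelian subgroup $U$ of rank two. The chain $F\ge C_F(U)\le C_F(U)U\ge U$ consists of subgroups of rank at least two, so $n_W(F)=n_W(U)$. Likewise $n_W(U)=n_W(E_0)=0$.

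Finally, a member of~$\cI$ is comparable with no other element of~$\cA$ of rank at least two. So every $G$-invariant function supported on~$\cI$ restricts on~$P$ to a function as in Theorem~\ref{thm:CT}(a). The last assertion follows.
\end{proof}

\begin{Not}\label{not:degree}
For $W\in\rT_0(P)^G$ we define the \emph{degree} $m_W\in\bbZ^{\cI/G}$ as follows. If $P$ is exceptional then $\cI=\varnothing$ and $m_W=0$. Otherwise, put $m_W=n_W/2p$ if $p$ is odd. If $p=2$, fix once and for all an isomorphism $\Lambda\cong\bbZ^{\cI/G}$ and let $m_W$ be the image of~$n_W$. Thus $W\mapsto m_W$ is an isomorphism $\rT_0(P)^G\to\bbZ^{\cI/G}$ when $P$ is not exceptional.
\end{Not}

\section{Constructing line bundles from families of characters}\label{sec:bundles}

Fix an injective homomorphism $\iota$ from the group of roots of unity of~$\kk$ to~$\bbC^*$. Its image consists of the roots of unity whose orders occur in~$\kk^*$. Through~$\iota$, we also regard each $\omega_C$ as a complex character.

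\begin{Cons}\label{cons:hat}
For a line~$C$, let $V_C$ be the quotient of $(C\smallsetminus\{1\})\times\bbC$ by the relations $(x^a,z)\sim(x,\iota(a)z)$ for $a\in\bbF_p^*$. This is a one-dimensional complex vector space. An element $g\in G$ gives a linear map $V_C\to V_{\cj gC}$ by $(x,z)\mapsto(gxg\inv,z)$, and $N_G(C)$ acts on~$V_C$ through~$\omega_C$.

Let $X\subseteq\cA$ be the complement of the open special edges. For each special edge $C<F$, take a copy of the sphere $V_C\cup\{\infty\}$ and attach it to~$X$ by identifying $0$ with the vertex~$C$ and $\infty$ with the vertex~$F$. The result is a finite $G$-CW-complex~$\hA$. Collapsing the circles of latitude gives a $G$-map $\hA\to\cA$.
\end{Cons}

Both sides of Theorem~\ref{thm:main} will be compared with the following group.

\begin{Def}\label{def:family}
Let $K$ be $\kk$ or~$\bbC$, and let $m\in\bbZ^{\cI/G}$. A \emph{$K$-valued family of degree~$m$} is a collection of homomorphisms $\chi_E:N_G(E)\to K^*$, for $E\in\cA$, such that
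\begin{enumerate}[(F1)]
\item $\chi_{\cj gE}(gxg\inv)=\chi_E(x)$ for all $g\in G$ and $x\in N_G(E)$;
\item $\chi_E=\chi_F$ on $N_G(E,F)$ for every ordinary edge $E<F$;
\item $\chi_C=\chi_F\cdot\omega_C^{m(F)}$ on $N_G(C,F)$ for every special edge $C<F$.
\end{enumerate}
The pairs $(m,\chi)$ form an abelian group $\Fam_K(G)$.
\end{Def}

\begin{Prop}\label{prop:Pic}
Assign to an equivariant line bundle on~$\hA$ its degrees on the spheres and the characters by which the groups $N_G(E)$ act on its fibers over the vertices. This gives isomorphisms
\[
\Pic^G(\hA)\cong\Fam_\bbC(G)\qquad\text{and}\qquad\Pic^G_\kk(\hA)\cong\Fam_\kk(G).
\]
\end{Prop}

\begin{proof}
For a finite $G$-CW-complex~$Y$, the equivariant Chern class identifies $\Pic^G(Y)$ with the Borel cohomology group $\rmH^2_G(Y;\bbZ)$; see~\cite{HY76} and~\cite[\S2]{Bal18}. For a finite group~$B$ we have $\rmH^1(B;\bbZ)=0$ and $\rmH^2(B;\bbZ)=\Hom(B,\bbC^*)$.

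Consider the isotropy spectral sequence
\[
E_1^{a,b}=\prod_{\sigma}\rmH^b(G_\sigma;\bbZ)\ \Longrightarrow\ \rmH^{a+b}_G(X;\bbZ),
\]
where $\sigma$ runs over representatives of the orbits of $a$-simplices of~$X$. The row $b=1$ is zero. The space $\cA/G$ is contractible and arises from $X/G$ by attaching $1$-cells, so $E_2^{a,0}=\rmH^a(X/G;\bbZ)=0$ for $a\ge2$. Hence $\rmH^2_G(X;\bbZ)=E_2^{0,2}$, which is the group of collections $(\chi_E)$ satisfying (F1) and~(F2).

Next let $C<F$ be a special edge, $B=N_G(C,F)$ and $S=V_C\cup\{\infty\}$. By the Thom isomorphism,
\[
\rmH^2_B(S;\bbZ)=\Hom(B,\bbC^*)\oplus\bbZ\cdot\tau .
\]
The Thom class $\tau$ has degree one on~$S$, is trivial at~$\infty$, and restricts at~$0$ to the Euler class of~$V_C$, which is~$\omega_C$. So a class on~$S$ is determined by its degree $d$ and its character $\psi$ at~$\infty$, both arbitrary, and its character at~$0$ is~$\psi\,\omega_C^d$.

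The space $\hA$ is glued from $X$ and the disjoint union of the spheres along the finite $G$-set of poles, on which $\rmH^1_G(-;\bbZ)$ vanishes. By Mayer--Vietoris, a class on~$\hA$ is a pair of classes, on $X$ and on the spheres, which agree at the poles. By Lemma~\ref{lem:local} there is one orbit of spheres for each class in~$\cI/G$, and agreement at the poles is~(F3). This proves the first isomorphism. The second is its restriction to families with values in the image of~$\iota$.
\end{proof}

\section{Constructing representations from families of characters}\label{sec:modules}

\begin{Not}\label{not:n}
Let $W\in\rT_0(P)^G$. We extend $n=n_W$ to all of~$\cA$. If $C$ is a non-central line in some $F\in\cI$, put $n(C)=n(F)$; this is well defined by Lemma~\ref{lem:local}(a). Put $n(C)=0$ for all other lines. The function $n$ is $G$-invariant and additive in~$W$, and it has the following properties.
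\begin{enumerate}[(i)]
\item $n(E)=n(F)$ for every ordinary edge $E<F$.
\item $W|_E\simeq\Omega^{n(E)}$ for every $E\in\cA_p(P)$.
\item For a special edge $C<F$ we have $n(C)=0$ and $\Omega^{n(F)}|_C\simeq\kk$, and $N_G(C)$ acts on $\sHom_C(\Omega^{n(F)},\kk)$ through $\omega_C^{-m_W(F)}$.
\end{enumerate}
Property~(i) follows from Proposition~\ref{prop:stable} and Lemma~\ref{lem:local}(a). Property~(ii) needs proof only for a line and odd~$p$. Then $n(E)$ is even, and $W|_E\simeq\kk$ because $\dim W\equiv1\bmod p$, as one sees on~$E_0$. In~(iii), the space in question is $\hat\rmH^{n(F)}(C,\kk)$, and for $p=2$ the action is trivial. For odd~$p$, the group $N_G(C)$ acts on $\rmH^2(C,\kk)\cong\Hom(C,\kk)$ through~$\omega_C\inv$. It therefore acts on $\hat\rmH^{2pm}(C,\kk)$ through $\omega_C^{-pm}=\omega_C^{-m}$.
\end{Not}

\begin{Cons}\label{cons:chi}
Let $M\in\rT_0(G)$, let $W=M|_P$, and put $m_M=m_W$. For $E\in\cA$, the space $\sHom_E(\Omega^{n(E)},M)$ is one-dimensional by~(ii) and~\eqref{eq:rigid}. The group $N_G(E)$ acts on it by $f\mapsto gfg\inv$, through a character that we call~$\chi_E(M)$. These characters satisfy~(F1), and tensoring morphisms shows that they are multiplicative in~$M$. Restriction from $F$ to~$E$, together with~(i), gives~(F2). For a special edge $C<F$, restriction and composition give $N_G(C,F)$-equivariant isomorphisms
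\[
\sHom_F(\Omega^{n(F)},M)\cong\sHom_C(\Omega^{n(F)},M)\cong\sHom_C(\kk,M)\otimes\sHom_C(\Omega^{n(F)},\kk).
\]
By~(iii) this is~(F3). So $\chi(M)$ is a $\kk$-valued family of degree~$m_M$.
\end{Cons}

To go back from families to modules we use the following gluing theorem.

\begin{Thm}[Balmer {\cite[Thm.\,1.4]{Bal15}}]\label{thm:glue}
Let $W$ be a $\kk P$-module. Suppose given, for each $g\in G$, a stable isomorphism $\sigma_g:W\to\cj gW$ over $P\cap P^g$, such that
\begin{enumerate}[\rm(I)]
\item for $h\in P$, the map $\sigma_h$ is stably the action of~$h$;
\item $\sigma_{g_2g_1}=\sigma_{g_2}\sigma_{g_1}$ stably over $P\cap P^{g_1}\cap P^{g_2g_1}$, for all $g_1,g_2\in G$.
\end{enumerate}
Then there are a $\kk G$-module $M$ and a stable isomorphism $f:M|_P\to W$ such that $f\circ g=\sigma_g\circ f$ stably over $P\cap P^g$, for all $g\in G$.
\end{Thm}

The module $M$ is stably a summand of $\Ind_P^GW$. So if $W$ is endotrivial, $M$ may be taken finite dimensional, and it is then endotrivial.

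\begin{Prop}\label{prop:modules}
The map $M\mapsto(M|_P,\chi(M))$ is an isomorphism from $\rT_0(G)$ onto the group of pairs $(W,\chi)$, where $W\in\rT_0(P)^G$ and $\chi$ is a $\kk$-valued family of degree~$m_W$. Moreover, $M$ is determined by $M|_P$ and the single character $\chi_E(M)$ for $E=\Omega_1(Z(P))$.
\end{Prop}

\begin{proof}
We begin with the last claim, which implies injectivity. Suppose that $M|_P\simeq\kk$ and that $\chi_E(M)=1$ for $E=\Omega_1(Z(P))$. Let $f\ne0$ in $\sHom_P(\kk,M)$. Restricting to~$E$ and using~\eqref{eq:rigid}, we see that $N_G(P)$ fixes~$f$. For $Q<P$, every element of $\sHom_Q(\kk,M)$ is restricted from~$P$, so its transfer to~$P$ is zero. The Mackey formula now gives
\[
\Res^G_P\,\mathrm{Tr}_P^G(f)=[N_G(P):P]\cdot f .
\]
So $\mathrm{Tr}_P^G(f):\kk\to M$ is a stable isomorphism over~$P$, and hence over~$G$.

For surjectivity, fix a pair $(W,\chi)$ and let $n$ be as in Notation~\ref{not:n}. We proceed in four steps.

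\smallskip
\emph{Step 1: Local modules.}
By~(F1) there are one-dimensional vector spaces $\ell_E$, for $E\in\cA$, and an action of $G$ on $\bigoplus_E\ell_E$ with $g\,\ell_E=\ell_{\cj gE}$, such that $N_G(E)$ acts on~$\ell_E$ through~$\chi_E$. Indeed, it suffices to induce $\chi_E$ to~$G$ for one $E$ in each orbit. Put
\[
M_E=\Omega^{n(E)}\otimes\ell_E .
\]
The diagonal action gives maps $g:M_E\to M_{\cj gE}$, compatible with products in~$G$. Since $\kk^*$ has no $p$-torsion, $p$-subgroups of $N_G(E)$ act trivially on~$\ell_E$.

For an edge $E<F$, the space $\sHom_E(M_F,M_E)$ is one-dimensional, by~(i) and~(iii). The stabilizer $N_G(E,F)$ acts on it through $\chi_E\chi_F\inv$ if the edge is ordinary, and through $\chi_E\chi_F\inv\omega_E^{-m_W(F)}$ if it is special. In both cases the action is trivial, by (F2) and~(F3). Choosing a non-zero element for one edge in each orbit and translating, we obtain stable $\kk E$-isomorphisms $r_{E,F}:M_F\to M_E$ with
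\begin{equation}\label{eq:equiv}
g\circ r_{E,F}=r_{\cj gE,\cj gF}\circ g\qquad\text{for all }g\in G.
\end{equation}

\emph{Step 2: Transitivity.}
For a $2$-simplex $D<E<F$ we have, over~$D$,
\[
r_{D,E}\circ r_{E,F}=c(D,E,F)\,r_{D,F}
\]
for a unique $c(D,E,F)\in\kk^*$. The cochain $c$ is a cocycle by associativity of composition, and it is $G$-invariant by~\eqref{eq:equiv}. By Remark~\ref{rem:top}, it is the coboundary of a $G$-invariant $1$-cochain. Rescaling the $r_{E,F}$ by this cochain preserves~\eqref{eq:equiv} and makes $c=1$.

\smallskip
\emph{Step 3: Comparison with $W$.}
By~(ii) we can choose stable $\kk E$-isomorphisms $\varphi_E:W\to M_E$ for all $E\in\cA_p(P)$. For an edge $E<F$ of~$\cA_p(P)$ we have $r_{E,F}\circ\varphi_F=b(E,F)\,\varphi_E$ with $b(E,F)\in\kk^*$. By Step~2, $b$ is a $1$-cocycle on the contractible complex~$\cA_p(P)$. After rescaling the~$\varphi_E$, we may assume that
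\begin{equation}\label{eq:phi}
r_{E,F}\circ\varphi_F=\varphi_E\qquad\text{over }E.
\end{equation}

\emph{Step 4: Gluing.}
Let $g\in G$ and $Q=P\cap P^g$. If $Q=1$, the stable category of~$Q$ is zero and we put $\sigma_g=0$. Otherwise, for $E\in\cA_p(Q)$, consider the stable $\kk E$-isomorphism
\[
\sigma_{g,E}=\varphi_{\cj gE}\inv\circ g\circ\varphi_E:\ W\to\cj gW .
\]
By \eqref{eq:equiv} and~\eqref{eq:phi}, $\sigma_{g,F}$ restricts to $\sigma_{g,E}$ when $E<F$. Since $W$ is $G$-stable, there is a stable isomorphism $\theta:W\to\cj gW$ over~$Q$. Write $\sigma_{g,E}=t_E\,\theta|_E$ with $t_E\in\kk^*$. Then $t_E=t_F$ along edges, so $t_E$ is a constant~$t$ on the connected complex~$\cA_p(Q)$. Put $\sigma_g=t\,\theta$. It restricts to $\sigma_{g,E}$ for every~$E$.

Condition~(II) is empty if the triple intersection is trivial. Otherwise it can be checked on one line $E$ in that intersection, by~\eqref{eq:rigid}, and there it is clear from the formula for~$\sigma_{g,E}$. For $h\in P$, the map $\sigma_h$ is a scalar $e(h)$ times the action of~$h$. By~(II), $e:P\to\kk^*$ is a homomorphism, so $e=1$. This is~(I).

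Theorem~\ref{thm:glue} now gives $M$ and $f:M|_P\simeq W$. For $E\in\cA_p(P)$ and $g\in N_G(E)$ we have $E\le P\cap P^g$, and over~$E$
\[
\varphi_E\circ f\circ g=\varphi_E\circ\sigma_{g,E}\circ f=g\circ\varphi_E\circ f .
\]
So $\varphi_E\circ f$ induces an $N_G(E)$-equivariant isomorphism
\[
\sHom_E(\Omega^{n(E)},M)\cong\sHom_E(\Omega^{n(E)},M_E)=\ell_E .
\]
Thus $\chi_E(M)=\chi_E$ for $E\le P$, and then for all $E\in\cA$ by~(F1).
\end{proof}

\section{The results}\label{sec:results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $P$ is not exceptional. Then $\rT(E_0)$ is infinite cyclic on~$\Omega^1$, so $\rT(G)=\bbZ\,\Omega^1\oplus\rT_0(G)$. By Notation~\ref{not:degree} and Propositions~\ref{prop:modules} and~\ref{prop:Pic},
\[
\rT_0(G)\cong\Fam_\kk(G)\cong\Pic^G_\kk(\hA).
\]
If $\kk$ is algebraically closed, write each character in a complex family as the product of its $p$-part and its $p'$-part. Since $\omega_C$ has order prime to~$p$, the $p'$-parts form a family of the same degree, with values in the image of~$\iota$, and the $p$-parts form a family of degree zero. So $\Pic^G(\hA)$ is the direct sum of $\Pic^G_\kk(\hA)$ and its $p$-power torsion subgroup.

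Suppose now that $P$ is exceptional. Then $\cI=\varnothing$, and Proposition~\ref{prop:modules} reads
\[
\rT_0(G)\cong\rT_0(P)^G\times\Fam_\kk(G).
\]
So the kernel of $\rT(G)\to\rT(P)$ is $\Fam_\kk(G)\cong\Pic^G_\kk(\hA)$. The group $P$ has at most one class of elementary abelian subgroups of rank two, so $\rT(P)^G=\rT(P)$ by Proposition~\ref{prop:stable}. This group is generated by $\Omega^1$ and~$\rT_0(P)^G$, so restriction is onto. If $p=2$ then $\rT(E_0)$ is zero or infinite cyclic, and the displayed decomposition splits the sequence.
\end{proof}

\begin{Rem}\label{rem:cyclic}
Let $p$ be odd and $P$ cyclic. Then $\rT(P)=\bbZ/2$ is generated by~$\Omega^1$, and $\chi_C(\Omega^2)$ is the character of $\hat\rmH^{-2}(C,\kk)$, namely~$\omega_C$. So $\rT(G)$ is obtained from $\Pic^G_\kk(\hA)$ by adjoining a square root of the line bundle with fibers~$V_C$. Compare~\cite{MT07}.
\end{Rem}

\begin{Rem}\label{rem:Balmer}
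The spectral sequence in the proof of Proposition~\ref{prop:Pic} also applies to~$\cA$. It identifies $\Pic^G(\cA)=\Pic^G(\QG)$ with the finite group of complex families of degree zero. Thus pull-back along $\hA\to\cA$ identifies $\Pic^G(\QG)$ with the torsion subgroup of $\Pic^G(\hA)$. The case $W=\kk$ of Proposition~\ref{prop:modules} recovers the descriptions of $\rT(G,P)$ in~\cite{Bal18} and~\cite[Thm.\,D]{Gro23}.
\end{Rem}

We turn to the group $\Ob_\kk(G)$.

\begin{Cor}\label{cor:Ob}
If $p=2$ or $\cI=\varnothing$ then $\Ob_\kk(G)=0$. If $p$ is odd, $\Ob_\kk(G)$ is the quotient of $\bbZ^{\cI/G}$ by the degrees of $\kk$-valued families. It is a quotient of $(\bbZ/(p-1))^s$, and $s\le p$.
\end{Cor}

\begin{proof}
Since $\Omega^1$ extends to~$G$, the group $\Ob_\kk(G)$ is the cokernel of $\rT_0(G)\to\rT_0(P)^G$. By Proposition~\ref{prop:modules}, a class $W$ is in the image exactly when there is a family of degree~$m_W$. The trivial characters form a family of degree~$m$ for every $m$ divisible by $p-1$. This gives everything except $s\le p$. Mazza~\cite{Maz08} proved that, for odd~$p$, a $p$-group has at most $p$ classes of maximal elementary abelian subgroups of rank two if its rank is at least three, and at most $p+1$ if its rank is two. In the latter case one class is that of~$E_0$.
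\end{proof}

This proves Theorem~\ref{thm:bound} apart from its last sentence, which follows from Proposition~\ref{prop:PSL} below. The degrees that occur can be described in one finite abelian group, as follows.

\begin{Not}\label{not:A}
Let $p$ be odd, $\kk$ algebraically closed and $\cI\ne\varnothing$. For a finite group~$H$, let $H^\circ$ be the smallest normal subgroup such that $H/H^\circ$ is an abelian $p'$-group. With $Z$ as in Lemma~\ref{lem:local}, put
\[
N=N_G(Z),\qquad \bar N=N/N^\circ,\qquad \omega=\omega_Z:\bar N\to\bbF_p^* .
\]
Let $F>Z$ be a maximal element of~$\cA$ of rank two. Let $K_F\le N_G(F)$ be generated by $N_G(F)^\circ$ and the subgroups $N_G(F)\cap N_G(C)^\circ$, for $C<F$ a non-central line. Let $A_F\le\bar N$ be the image of $N\cap K_F$.

Choose representatives $E_1,\dots,E_s$ of $\cI/G$ containing~$Z$, and put $A_i=A_{E_i}$ for $i\ge1$. Let $\cA_i$ consist of the conjugates of~$E_i$ and their non-central lines, and let $\cA_0$ consist of all remaining elements of~$\cA$. Let $A_0\le\bar N$ be the intersection of the kernels of the characters~$\chi_Z$, taken over all collections $(\chi_E)_{E\in\cA_0}$ that satisfy (F1) and~(F2).
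\end{Not}

\begin{Thm}\label{thm:formula}
In Notation~\ref{not:A}, the map $M\mapsto(m_M,\chi_Z(M))$ is an isomorphism
\[
\rT_0(G)\cong\big\{(m,\chi)\in\bbZ^s\times\Hom(\bar N,\kk^*)\ \big|\ \chi|_{A_0}=1\text{ and }\chi|_{A_i}=\omega^{m_i}\text{ for }i\ge1\big\}.
\]
Consequently $\Ob_\kk(G)$ is dual to the group
\[
R=\big\{(\omega(a_1),\dots,\omega(a_s))\ \big|\ a_i\in A_i\text{ for }0\le i\le s,\ \ a_0a_1\cdots a_s=1\big\}\le(\bbF_p^*)^s .
\]
If $G$ has $p$-rank two then $A_0=A_{E_0}$.
\end{Thm}

\begin{proof}
Injectivity is the last claim of Proposition~\ref{prop:modules}. By Lemma~\ref{lem:local}, each ordinary edge lies within one of $\cA_0,\dots,\cA_s$, and each special edge is conjugate to one of the edges $Z<E_i$. So a family of degree~$m$ consists of collections on $\cA_0,\dots,\cA_s$ satisfying (F1) and~(F2), such that
\[
\chi_{E_i}=\chi_Z\,\omega^{-m_i}\quad\text{on }N_G(Z,E_i)\qquad\text{for }i\ge1 .
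\]
The characters $\chi_Z$ arising from collections on~$\cA_0$ form a subgroup of $\Hom(\bar N,\kk^*)$. By duality, they are exactly the characters trivial on~$A_0$.

Let $F$ be as in Notation~\ref{not:A} and let $\psi$ be a character of $N_G(Z,F)$. We claim that the following are equivalent:
\begin{itemize}
\item $\psi$ is the restriction of $\chi_F$, for some collection satisfying (F1) and~(F2) on the conjugates of~$F$ and their non-central lines;
\item $\psi$ is trivial on $N\cap K_F$.
\end{itemize}
In any such collection, $\chi_F$ is trivial on~$K_F$. Conversely, suppose that $\psi$ is trivial on $N\cap K_F$. Since $\kk^*$ is divisible, $\psi$ extends to a character $\chi_F$ of the abelian group $N_G(F)/K_F$. If $F$ has a non-central line~$C$, then the restriction of $\chi_F$ to $N_G(C,F)$ is trivial on $N_G(F)\cap N_G(C)^\circ$, so it extends to a character $\chi_C$ of~$N_G(C)$. The edges joining a conjugate of~$F$ to a non-central line form one orbit, by Lemma~\ref{lem:local}(b). So the conjugates of $\chi_F$ and~$\chi_C$ form the required collection.

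The claim, for $F=E_i$ and $\psi=\chi_Z\omega^{-m_i}$, gives the description of~$\rT_0(G)$. If $G$ has $p$-rank two, $\cA_0$ consists of the central lines, the conjugates of~$E_0$ and their non-central lines. The claim for $F=E_0$ then gives $A_0=A_{E_0}$.

Finally, $m$ is a degree if and only if the character $(1,\omega^{m_1},\dots,\omega^{m_s})$ of $A_0\times\dots\times A_s$ factors through the multiplication map to~$\bar N$. This means that $\prod_i r_i^{m_i}=1$ for all $(r_i)\in R$. Since $\bbZ^s\to\Hom(R,\bbF_p^*)$ is onto, Corollary~\ref{cor:Ob} gives $\Ob_\kk(G)\cong\Hom(R,\bbF_p^*)$.
\end{proof}

\section{The finite simple groups}\label{sec:simple}

In this section $p$ is odd. The first two propositions hold over any field~$\kk$. We use repeatedly that a $\kk$-valued character is trivial on $p$-elements and on perfect subgroups.

\begin{Prop}\label{prop:Alt}
Let $G$ be $\Alt_n$ or~$\Sym_n$, with $p^2\le n<p^2+p$. Then $\cI$ is the conjugacy class of an elementary abelian group $F$ acting regularly on $p^2$ points, and $\Ob_\kk(G)\simeq\bbZ/(p-1)$. Modulo torsion, $\rT(G)$ is freely generated by $\Omega^1$ and a module which restricts to $\kk$ on~$E_0$ and to $\Omega^{2p(p-1)}$ on~$F$.
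\end{Prop}

\begin{proof}
A maximal elementary abelian $p$-subgroup of a symmetric group is a direct product of regular ones, with fewer than $p$ fixed points. Identify $p^2$ of the points with~$\bbF_p^2$. Up to conjugacy in~$\Sym_n$, the maximal subgroups are then the translation group~$F$ and the group $D$ of rank~$p$ generated by the $p$-cycles $c_y$, where $c_y$ translates the row $\bbF_p\times\{y\}$.

Fix a generator $a$ of~$\bbF_p^*$. Let $u(x,y)=(x,a\inv y)$, and let $v_y$ multiply by~$a$ on row~$y$ and fix all other points. These are odd permutations normalizing~$D$. As $u$ normalizes~$F$, the class of~$F$ does not split in~$\Alt_n$, so $s=1$. The subgroup $\SL_2(p)\le N_G(F)$ is transitive on the lines of~$F$, so they are all central.

Let $\chi$ be a family of degree~$m$. Let $Z=F\cap D$ be the group of translations along the rows, and let $t=\diag(a,a\inv)\in\SL_2(p)$. Then $t$ normalizes $Z$, $F$ and~$D$, and $\omega_Z(t)=a$. Since $\SL_2(p)$ is generated by $p$-elements, $\chi_F(t)=1$. By (F2) and~(F3), $\chi_D(t)=\chi_Z(t)=a^m$. Now
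\[
t=(u\,v_1)\cdot\prod_{y\ne1}v_y .
\]
Both factors are even and normalize~$D$. The first fixes row~$0$ pointwise and the second fixes row~$1$ pointwise. An even permutation fixing row~$y$ pointwise lies in a perfect subgroup $\Alt_{n-p}\le C_G(c_y)$. So (F2), for the edges $\langle c_y\rangle<D$, shows that $\chi_D$ is trivial on both factors. Hence $a^m=1$ and $p-1$ divides~$m$. We conclude by Corollary~\ref{cor:Ob}.
\end{proof}

\begin{Prop}\label{prop:PSL}
Let $G=\PSL_p^\eps(q)$ with $p\mid q-\eps$, and suppose that $9\mid q-\eps$ if $p=3$. Then $s=p$ and $\Ob_\kk(G)\simeq(\bbZ/(p-1))^p$.
\end{Prop}

\begin{proof}
Put $\tilde G=\PGL_p^\eps(q)$, in which $G$ has index~$p$. In the unitary case we use an orthonormal basis. Let $D$ be the group of elements of order dividing~$p$ in the diagonal torus of~$G$. If $p\ge5$ then $D$ has rank at least $p-2\ge3$. If $p=3$ then $D$ has rank two, which is the $3$-rank of~$G$, and we take $E_0=D$. In both cases $D\notin\cI$.

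Let $\zeta$ be a primitive $p$-th root of unity in~$\bbF_{q^2}$, let $z=\diag(\zeta^j)_{0\le j<p}$, and let $x$ be the cyclic permutation matrix. They generate an absolutely irreducible extraspecial group, whose image $F\le G$ is elementary abelian of rank two. It is well known that $C_{\tilde G}(F)=F$ and $N_{\tilde G}(F)/F=\SL(F)$; see~\cite[\S4.6]{KL90}. The matrix $y=\diag(\zeta^{j(j-1)/2})_{0\le j<p}$ has order~$p$ and induces a transvection on~$F$. Its determinant $\zeta^{\binom p3}$ is $1$ for $p\ge5$, and is a cube in the cyclic group of order $q-\eps$ for $p=3$. So the image of $y$ lies in~$G$. It follows that $N_{\tilde G}(F)$ lies in~$G$ and is generated by $p$-elements.

The $\tilde G$-class of~$F$ therefore splits into $p$ classes of~$G$. They consist of homogeneous members of~$\cI$; for $p=3$ they do not contain~$D$, whose preimage in $\SL_3^\eps(q)$ is abelian. By Corollary~\ref{cor:Ob} we get $s=p$. The diagonal elements of~$\tilde G$ centralize~$D$, so they preserve $\rT_0(G)$, and they permute the $p$ classes transitively. It thus suffices to show that $p-1$ divides $m(F)$ for every family $\chi$ of degree~$m$.

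Let $Z<F$ be generated by the image of~$z$. Choose $t\in N_G(Z,F)$ such that $a=\omega_Z(t)$ generates~$\bbF_p^*$. As $t$ permutes the eigenspaces of~$z$, it lies in the monomial subgroup $H\le G$, which normalizes~$D$. Since $\chi_F=1$, conditions (F2) and~(F3) give $\chi_D(t)=\chi_Z(t)=a^{m(F)}$.

The group $H$ is generated by its intersections with the images of the groups $\SL_2^\eps(q)\cong\SL_2(q)$ acting on two coordinates. These are perfect because $q\ge4$. Each of them centralizes a line of~$D$. For the first two coordinates, take the line generated by $\diag(1,1,\zeta,\zeta\inv,1,\dots,1)$ if $p\ge5$, and by $\diag(\xi,\xi,\xi^{-2})$ with $\xi$ of order~$9$ if $p=3$. By~(F2), $\chi_D$ is trivial on~$H$. Hence $a^{m(F)}=1$.
\end{proof}

Taking $q\equiv1\bmod p^2$ completes the proof of Theorem~\ref{thm:bound}. From now on we work in Notation~\ref{not:A}.

\begin{Lem}\label{lem:AF}
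Let $F>Z$ be a maximal element of~$\cA$ of rank two.
\begin{enumerate}[\rm(a)]
\item Let $F$ be homogeneous. Then $\omega(A_F)=\bbF_p^*$. If $C_G(F)=F$ then $A_F$ is cyclic of order $p-1$, generated by the image of an element acting as a generator $a$ of~$\bbF_p^*$ on $F/Z$ and as $a\inv$ on~$Z$.
\item Let $C<F$ be a non-central line. Then $A_F$ is the image of $N_G(F)\cap N_G(C)^\circ$, a subgroup of $N_G(F)\cap C_G(C)$. It is trivial if $N_G(C)\le N_G(F)$.
\item Let $C<F$ be a non-central line and let $J\le C_G(C)$ be a perfect subgroup containing a line $Y\ne C$. Then $\omega(A_F)\supseteq\omega_Y(N_J(Y))$. If $C_G(C)=C\times J$ and $C_G(F)=F$, then $\omega$ maps $A_F$ isomorphically onto $\omega_Y(N_J(Y))$.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) Here $K_F=N_G(F)^\circ$, which induces $\SL(F)$ on~$F$. If $C_G(F)=F$ then $(N\cap K_F)/F$ is a Borel subgroup of~$\SL(F)$.

(b) By Lemma~\ref{lem:local}(b), $N_G(F)\le N$ and the non-central lines of~$F$ are conjugate in~$N_G(F)$. Now use that $H^\circ\le N^\circ$ for every $H\le N$, and that $N_G(C)^\circ\le C_G(C)$.

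(c) By Lemma~\ref{lem:local}(a) we may assume that $F=CY$. Then $N_J(Y)$ lies in $N_G(F)\cap N_G(C)^\circ$, and it acts in the same way on $Y\cong F/C\cong Z$. Under the extra hypotheses $N_G(F)\cap N_G(C)^\circ=C\times N_J(Y)$, and the kernel of $\omega$ on this group is the $p$-group~$F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
By Corollary~\ref{cor:Ob} we may assume that $p$ is odd and $\cI\ne\varnothing$. In particular $P$ is not abelian. By Theorem~\ref{thm:main} and Corollary~\ref{cor:Ob}, the rank of $\rT(G)$ is $s+1\ge2$. We go through the classification, treating $B_2(2)'$, $G_2(2)'$ and ${}^2G_2(3)'$ under their other names and the Tits group with the sporadic groups. Normalizers and centralizers in the latter groups are taken from~\cite{ATLAS} and~\cite[\S5.3]{GLS98}.

\smallskip
\emph{Step 1: Alternating groups.}
A maximal element of~$\cA$ of rank two has either two orbits of length~$p$, in which case $n<3p$ and $P$ is abelian, or one orbit of length~$p^2$. The second case is Proposition~\ref{prop:Alt}.

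\smallskip
\emph{Step 2: Groups of Lie type in characteristic~$p$.}
By the Borel--Tits theorem \cite[\S3.1]{GLS98}, each $p$-local subgroup $H$ satisfies $C_H(O_p(H))\le O_p(H)$, and $N_G(Q)$ is parabolic whenever $Q=O_p(N_G(Q))$. Let $F>Z$ be maximal of rank two.

Suppose that $C<F$ is non-central, and put $Q=O_p(N_G(C))$. This group lies in every Sylow $p$-subgroup of~$C_G(C)$. By Lemma~\ref{lem:local}(a), $F$ centralizes~$Q$, so $F\le Q$ and $F=\Omega_1(Q)$. Thus $N_G(C)\le N_G(F)$ and $A_F=1$.

Suppose that $F$ is homogeneous. Then $Q=O_p(N_G(F))$ centralizes~$F$, so $F=\Omega_1(Q)$ and $N_G(F)=N_G(Q)$ is a proper parabolic subgroup. It is not a Borel subgroup, so $G$ has Lie rank at least two. Also $F$ is normal in a Sylow subgroup. An elementary abelian subgroup of rank three in that Sylow subgroup would meet $C_G(F)$ in rank at least two and so contain~$F$, contrary to maximality. Hence $G$ has $p$-rank two, and $G=\PSL_3(p)$ by \cite[Table~3.3.1]{GLS98}.

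So $R=1$ unless $G=\PSL_3(p)$, which is treated in Step~5.

\smallskip
\emph{Step 3: Groups of Lie type in other characteristics.}
Write $G$ as the central quotient of a group $\hat G$ of simply connected type. If $p\nmid|Z(\hat G)|$, then $G$ and $\hat G$ have the same~$s$. By \cite[Thm.\,3.1]{CGMN22}, $s\geq 1$ then forces $G={}^3D_4(q)$ with $p=3$, and here $s=1$. This case is treated in Step~4.

Otherwise $G$ is $\PSL_n^\eps(q)$ with $p\mid\gcd(n,q-\eps)$, of $p$-rank at least $n-2$, or $p=3$ and $G$ is $E_6^\eps(q)$, of $3$-rank at least~$5$. Glauberman and Mazza~\cite{GM10} proved that a $p$-group with a maximal elementary abelian subgroup of rank two has rank at most~$p$, for odd~$p$. This leaves only $\PSL_p^\eps(q)$. If $p=3$ and $9\nmid q-\eps$ then $P$ is abelian. All other cases are covered by Proposition~\ref{prop:PSL}.

\smallskip
By~\cite{LM15}, the sporadic pairs $(G,p)$ with $p$ odd and $\rT(G)$ of rank at least two are $(M_{24},3)$, $(He,3)$, $(Co_1,5)$, the Monster with $p=7$, and the eight pairs in the table of Step~5. The first four have $s=1$.

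\smallskip
\emph{Step 4: The cases ${}^3D_4(q)$, $(M_{24},3)$, $(He,3)$, $(Co_1,5)$, and the Monster with $p=7$.}
In each case $s=1$. We show that $|\bar N|=p-1$ and that $\omega(A_0)=\omega(A_1)=\bbF_p^*$. Then $A_0=A_1=\bar N$, so $R=\bbF_p^*$, as claimed.

For $M_{24}$ and $He$ we have $N=3{\cdot}\Sym_6$ and $N=3{\cdot}\Sym_7$, and a non-central line has centralizer $3\times\PSL_3(2)$. For ${}^3D_4(q)$, with $q\equiv\eps\bmod3$, we have
\[
N=\big((q^2+\eps q+1)\circ\SL_3^\eps(q)\big).3.2,
\]
where the outer involution inverts the cyclic factor of odd order, and the centralizer of a non-central line contains $\SL_2(q^3)$; see~\cite{Kle88} and \cite[Table~4.7.3A]{GLS98}. In all three cases $|\bar N|=2$ and the $3$-rank is two. Elements of order~$3$ are inverted in $\PSL_3(2)$ and in $\SL_2(q^3)$. So Lemma~\ref{lem:AF}(a),(c) gives $\omega(A_F)=\bbF_3^*$ for both $F=E_0$ and $F=E_1$.

For $Co_1$ and the Monster we have $N=5^{1+2}{:}\GL_2(5)$ and $N=7^{1+4}{:}(3\times2\Sym_7)$, so $|\bar N|=p-1$. The non-central lines have centralizers $5\times J_2$ and $5\times(\Alt_5\times\Alt_5).2$ in the first case, and $7\times He$ in the second. These have $p$-rank three. By Lemma~\ref{lem:local}(a), $E_1$ is homogeneous, so $\omega(A_1)=\bbF_p^*$. It remains to treat~$A_0$. Let $(\chi_E)$ be any collection on~$\cA_0$ satisfying (F1) and~(F2).

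The Monster has a subgroup $U>Z$ of order~$7^2$, normal in~$P$, whose normalizer $7^{2+1+2}{:}\GL_2(7)$ induces $\GL(U)$. As $P$ has rank three, $U$ is not maximal in~$\cA$ (see Step~2), so $U\in\cA_0$. By~(F2), $\chi_Z$ is trivial on $N\cap N_G(U)^\circ$. This group acts on~$Z$ through all of~$\bbF_7^*$, so $\omega(A_0)=\bbF_7^*$.

In $Co_1$, the group $P$ has a unique abelian subgroup $D$ of index~$5$, and $N_G(D)=5^3{:}(4\times\Alt_5).2$. The subgroup $\Alt_5$ acts on~$D$ as $\Omega_3(5)$, so $N_G(D)/D$ is its full normalizer $\bbF_5^*\times\SO_3(5)$ in $\GL(D)$. The character $\chi_D$ is trivial on~$\Omega_3(5)$. Up to conjugacy, $D$ lies in a centralizer $C\times J_2$, and $N_{J_2}(D)=5^2{:}D_{12}$. An element of order~$6$ of this group has determinant~$1$ on~$D$, so it lies in $\SO_3(5)\smallsetminus\Omega_3(5)$. By (F2) for the edge $C<D$, the character $\chi_D$ is trivial on it, and hence on~$\SO_3(5)$. The stabilizer of~$Z$ in $\SO_3(5)\cong\PGL_2(5)$ acts on~$Z$ through all of~$\bbF_5^*$. By (F2) for $Z<D$, we get $\omega(A_0)=\bbF_5^*$.

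\smallskip
\emph{Step 5: The remaining cases.}
Here $P$ is extraspecial of order~$p^3$ and exponent~$p$, and $N=P\rtimes\Gamma$ for a $p'$-subgroup $\Gamma\le\GL(P/Z)$. Thus $\bar N=\Gamma^{\mathrm{ab}}$ and $\omega=\det$. By Lemma~\ref{lem:local}(b), the classes of subgroups $F\in\cA$ of rank two correspond to the $\Gamma$-orbits of one-dimensional subspaces $F/Z$ of~$P/Z$. An element of~$\Gamma$ that centralizes $F/Z$ and~$Z$ is unipotent, hence trivial. So $C_G(F)=F$.

For $\PSL_3(p)$, the group $\Gamma$ is diagonal. The two homogeneous classes correspond to the two axes, and $A_F=1$ for the other classes by Step~2. By Lemma~\ref{lem:AF}(a), the two non-trivial groups $A_F$ are $\{\diag(a,a^{-2})\}$ and $\{\diag(b^{-2},b)\}$. Their intersection is cyclic of order $\gcd(3,p-1)$, and $\omega$ is injective on it. This gives~$R$.

The other groups are listed below; see~\cite{RV04} for $\Gamma$ and the homogeneous classes. The fourth column has one entry for each class of~$F$. The entry is ``h'' if $F$ is homogeneous, and otherwise is the centralizer of a non-central line of~$F$.
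\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|c|l|l|l}
G&p&\Gamma&\text{classes of }F&|A_F|\\ \hline
M_{12}&3&2^2&\text{h},\ \text{h},\ 3\times\Alt_4&2,\,2,\,1\\
{}^2F_4(2)'&3&D_8&\text{h},\ \text{h}&2,\,2\\
HS&5&8{:}2&5\times\Alt_5,\ 5^2&2,\,1\\
Ru&5&4\wr2&\text{h},\ 5\times\Alt_5&4,\,2\\
He&7&\Sym_3\times3&\text{h},\ 7\times\PSL_3(2),\ 7\times D_{14}&6,\,3,\,1\\
O'N&7&D_8\times3&\text{h},\ \text{h},\ 7^2&6,\,6,\,1\\
Fi_{24}'&7&\Sym_3\times6&\text{h},\ \text{h},\ 7\times\Alt_7&6,\,6,\,3\\
\text{Monster}&13&3\times4\Sym_4&\text{h},\ 13\times\PSL_3(3)&12,\,3
\end{array}
\]
The last column follows from Lemma~\ref{lem:AF}; for $M_{12}$, note that $F$ is self-normalizing in $3\times\Alt_4$. The lemma also shows that $\omega$ is injective on each~$A_F$. So $R$ is isomorphic to the kernel of the multiplication map $\prod_FA_F\to\Gamma^{\mathrm{ab}}$, where $F$ runs over the classes. We compute this kernel one prime at a time.

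Its $2$-part is trivial in every row. For $HS$, $He$ and the Monster, only one $A_F$ has even order. For $M_{12}$, ${}^2F_4(2)'$, $O'N$ and $Fi_{24}'$, the two $2$-parts are generated by reflections whose $(-1)$-eigenspaces are the two homogeneous~$F/Z$. These reflections are not conjugate in~$\Gamma$. Now $\Gamma$ is the product of a dihedral group of order $4$, $8$ or~$12$ and a group of odd order, so their images in $\Gamma^{\mathrm{ab}}$ are independent.

For $Ru$, the group $\Gamma$ is the monomial group in $\GL_2(5)$. For the homogeneous class, $A_F$ is generated by an element with eigenvalues $2$ and~$4$. It has non-zero trace, so it is diagonal, and the homogeneous class corresponds to the axes. For the other class, $A_F$ is generated by a reflection fixing pointwise a subspace that is not an axis. This reflection is antidiagonal, so the two groups $A_F$ meet trivially in~$\Gamma^{\mathrm{ab}}$.

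The $3$-part of the kernel can be non-trivial only in the last four rows. There the $3$-part of $\Gamma^{\mathrm{ab}}$ has order~$3$, and the number of classes with $3$ dividing $|A_F|$ is $2$, $2$, $3$ and $2$, respectively. So $R$ is $\bbZ/3$ for $He$, $O'N$ and the Monster, is $(\bbZ/3)^2$ for $Fi_{24}'$, and is trivial in the first four rows. This completes the proof.
\end{proof}

\end{document}
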